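# Affinoids in local Shimura varieties and supercuspidal representations of totally ramified type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a tamely ramified reductive group and a supercuspidal representation of any depth attached to a totally tamely ramified torus, we construct affinoids with good reduction in each basic local Shimura variety of the group. The reductions are pull-backs of Lang torsors of Heisenberg groups. For epipelagic representations they are Artin–Schreier varieties of quadratic forms. Their middle cohomology is the entire contribution of the representation to the cohomology of the tower, and it realizes the local Langlands and Jacquet–Langlands correspondences.

## Introduction

Let $K$ be a non-archimedean local field whose residue field $k$ has characteristic $p$ and $q$ elements. Let $G$ be a connected reductive group over $K$ that splits over a tame extension. Let $\mu$ be a minuscule conjugacy class of cocharacters, with field of definition $E$. The associated basic local Shimura varieties have dimension $d=\langle2\rho,\mu\rangle$. Their cohomology carries actions of $G(K)$, of an inner form $G_b(K)$ and of the Weil group $W_E$. It is expected to realize the local Langlands correspondence (LLC) and the local Jacquet–Langlands correspondence (LJLC).

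For the Lubin–Tate tower, Yoshida [Yo], Weinstein [We] and Boyarchenko–Weinstein [BW] found parts of this realization in explicit varieties over the residue field. Imai and Tsushima [IT1] proved that, for $p\nmid n$, an affinoid whose reduction is the perfection of
$$z^q-z=\sum_{1\le i\le j\le n-1}y_iy_j$$
realizes both correspondences for the simple supercuspidal representations of $GL_n(K)$. They treated $p\mid n$ in [IT2]. Tokimoto [To] and Onishi [On] obtained such results for minimal admissible pairs with totally and partially ramified extensions. Mieda [Mi] gave a criterion for the cohomology of a reduction to embed in that of the tower.

For other towers, Takaya [Ta] constructed affinoids around certain unramified CM points, and deduced that an explicit representation occurs in the middle cohomology. Hansen–Kaletha–Weinstein [HKW] study the Euler characteristic without the Weil action. Cotner–Feng [CF] compare the Fargues–Scholze parameters of Yu's representations with those of Kaletha.

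Here we treat totally ramified CM points for all $(G,\mu)$ and in all depths, and we show that the affinoids miss nothing. We call a supercuspidal representation *of totally ramified type* if it comes from a Yu datum whose smallest twisted Levi subgroup is a torus $T$ that remains elliptic over the maximal unramified extension. Subsection 1.3 has the precise definition. Up to character twists, this class contains:

- for $GL_n$ with $p\nmid n$, all representations attached to totally ramified admissible pairs, minimal or not;
- for $p$ prime to the order of the Weyl group, all regular supercuspidal representations [Ka2] attached to such tori, among them the epipelagic representations of [Ka1].

Let $V_\mu$ be the minuscule representation of $\widehat G\rtimes W_E$ attached to the tower, and let $\varphi_\pi$ denote the Fargues–Scholze parameter [FS] of $\pi$.

**Theorem.** *Let $\pi$ be a supercuspidal representation of $G(K)$ of totally ramified type, with torus $T$. For each $\nu\in X_*(T)$ in the class $\mu$, there is an affinoid $\mathcal U_\nu$ in a local Shimura variety of finite level with the following properties.*

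- *It has a smooth formal model whose special fiber is*
$$\mathsf X_\nu=\{(y,h)\in\mathbf A^d\times\mathsf H\mid h^{-1}\sigma(h)=F_\nu(y)\},$$
*where $\mathsf H$ is a Heisenberg group over $k$ with Frobenius $\sigma$ and $F_\nu$ is an explicit quadratic map. If $\pi$ is epipelagic, this is $z^q-z=Q_\nu(y)$ with $Q_\nu$ a non-degenerate quadratic form.*
- *By compact induction, $H^d_c(\mathsf X_\nu)$ gives an explicit irreducible supercuspidal representation $\pi_\nu$ of $G_b(K)$, and $\varphi_{\pi_\nu}=\varphi_\pi$.*
- *The $\pi$-part of the cohomology of the tower lies in degree $d$, and the natural map from $\bigoplus_\nu\pi_\nu$ to it is an isomorphism. After the Tate twist by $d/2$, the group $W_E$ acts on the sum of the multiplicity spaces by $V_\mu\circ\varphi_\pi$.*

The precise statements are Theorem 2.3, Corollary 4.3 and Theorem 6.1. The case of [IT1] is Example 6.2. By the LLC we mean that of Fargues–Scholze, and by the LJLC the explicit transfer $\pi\mapsto\pi_\nu$, which preserves this parameter. We do not compare them with Kaletha's normalizations.

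The vanishing of the cohomology away from the CM points holds more generally. Theorem 5.1 proves it for Yu data with any smallest twisted Levi subgroup, with CM points replaced by the flag varieties of that subgroup. We prove good reduction only in the totally ramified case, because Lemma 2.1 needs that hypothesis.

In Section 1, we study the Gauss valuation on the circle of the Fargues–Fontaine curve through the point of modification. The reduction is a projective line with $0$ and $\infty$ glued by Frobenius. Our use of it was suggested by the construction of Kloosterman sheaves in [HNY]. In Section 2, we construct the affinoids and compute their reductions. Sections 3 and 4 treat the group action on the reductions and their cohomology. In Section 5, we prove the vanishing by a stationary phase argument. In Section 6, we deduce the realization of the correspondences.

### Notation

Fix a uniformizer $\varpi$, a completed algebraic closure $C$ of $K$ with residue field $\bar k$, a prime $\ell\ne p$, a square root of $q$ in $\overline{\mathbf Q}_\ell$, and a non-trivial character $\psi$ of $k$. Let $\breve K$ be the completed maximal unramified extension. Valuations are additive with $v(\varpi)=1$, and on rings we only require $v(ab)\ge v(a)+v(b)$. We put $\operatorname{gr}A=\bigoplus_{a\in\mathbf Q}A_{\ge a}/A_{>a}$.

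## 1. Local Shimura varieties

### 1.1. Period maps

Let $S=\operatorname{Spa}(R,R^+)$ be a strictly totally disconnected perfectoid space over $C^\flat$. Such spaces form a basis of the v-topology, and we describe v-sheaves by their points on them. The untilt $R^\sharp$ defines a divisor $\infty$ on the Fargues–Fontaine curve $X_S=Y_S/\phi^{\mathbf Z}$. Let $\xi$ be a local equation of $\infty$, and put $L^+G=G(B_{\rm dR}^+)$.

For $b\in G(\breve K)$, let $\mathcal M_b$ be the space of modifications $g\colon\mathcal E_b\dashrightarrow\mathcal E_1$ at $\infty$ whose germ lies in $L^+G\,\mu(\xi)\,L^+G$. We write $g$ also for the germ. The group $G(K)$ acts on the left, and $\operatorname{Aut}\mathcal E_b$ acts on the right. We use the following facts from [SW, Lectures 19 and 23] and [FS, III.4].

- The maps $\pi_{\rm GM}(g)=L^+G\cdot g$ and $\pi_{\rm HT}(g)=g\cdot L^+G$ take values in flag varieties $\mathrm{Fl}_{\rm GM}$ and $\mathrm{Fl}_{\rm HT}$ of dimension $d$.
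- The map $\pi_{\rm GM}$ is a $G(K)$-torsor over an open subspace. So $U\backslash\mathcal M_b$ is a smooth rigid space for each open subgroup $U\subset G(K)$.
- The non-empty fibers of $\pi_{\rm HT}$ are torsors under $\operatorname{Aut}\mathcal E_b$. The images of $\pi_{\rm HT}$ for non-isomorphic $\mathcal E_b$ are disjoint.
- If $b$ is basic, the automorphism group scheme of $\mathcal E_b$ is $G_b\times X_S$. Inversion identifies $\mathcal M_b$ with a space of the same kind for $(G_b,\mu^{-1})$ and exchanges the period maps.

Let $V_\mu$ be the representation whose Hecke operator is given by these modifications. It is $r_\mu$ or its dual, according to the sign convention. Let $\mathcal K\subset G(K)$ be open and compact modulo the center, and let $\kappa$ be an irreducible representation of $\mathcal K$, with associated local system $\mathcal L_\kappa$. The $\pi$-part of the cohomology for $\pi=\operatorname{c-Ind}_{\mathcal K}^{G(K)}\kappa$ is, by [FS, IX.3],
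$$R\Gamma_c(\mathcal K\backslash\mathcal M_b,\mathcal L_\kappa)[d](d/2)=i_b^*\,T_{V_\mu}\,i_{1!}\pi. \tag{1.1}$$

All our statements are compatible with twists by characters of $(G/G_{\rm der})(K)$. Indeed, $\mathcal M_b$ maps equivariantly to a torsor under this group, and parameters are compatible with twists [FS, IX.6]. So we may assume that $\kappa$ has finite image. Geometric arguments are carried out with a lattice in $\kappa$ modulo $\ell^n$. If $\pi$ is admissible, the invariants of the integral form of (1.1) under an open pro-$p$ subgroup are perfect [FS, IX.2.2], so we can pass to the limit.

A *closed polydisc* is the sheaf of tuples $(y_\alpha)$ in $R^\sharp$ with $v(y_\alpha)\ge c_\alpha$ for the spectral valuation, where $c_\alpha\in\mathbf Q$. It is the canonical compactification of an affinoid polydisc. It is proper, and local systems have the same cohomology on it as on the affinoid.

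### 1.2. The Gauss valuation

Choose $\varpi^\flat\in C^\flat$ with $(\varpi^\flat)^\sharp=\varpi$, together with compatible roots. Put
$$\eta=[\varpi^\flat],\qquad u=\varpi/\eta,\qquad\xi=u-1,\qquad\bar R=R^\circ/R^{\circ\circ}.$$
On $Y_S$ we have the Gauss valuations $v_s(\sum[a_j]\varpi^j)=\inf(s\,v(a_j)+j)$ for $s>0$, and the corresponding annuli $Y_I$ (see [FF]). They satisfy $v_s(\phi f)=v_{qs}(f)$. The divisor $\xi=0$ lies on the circle $Y_{[1,1]}$.

Put $\mathcal O=W_{\mathcal O_K}(R^\circ)[[\xi]]/(\eta u-\varpi)$. The element $\xi$ is regular in this ring, and
$$\mathcal O/\xi=R^{\sharp\circ},\qquad\mathcal O/\eta=(R^\circ/\varpi^\flat)[[\xi]].$$
Hence $\mathcal O\subset B_{\rm dR}^+$ and $\mathcal O[1/\xi]\cap B_{\rm dR}^+=\mathcal O$. Put $\mathbb A^+=\mathcal O[1/\varpi]$ and $\mathbb A=\mathbb A^+[1/\xi]$, with the valuation given by $\mathbb A_{\ge a}=\eta^a\mathcal O[1/\xi]$. Then $\mathbb A^+$ is complete. Let $\widehat{\mathbb A}$ be the completion of $\mathbb A$.

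The power-bounded functions on $Y_{[1,1]}$ reduce modulo $\eta$ to $(R^\circ/\varpi^\flat)[u^{\pm1}]$. So taking germs embeds the functions on this circle isometrically into $\mathbb A^+$. In particular, the ring $B_e$ of functions on $X_S$ with poles only at $\infty$ is a subring of $\mathbb A$ on which $v=v_1$. Every finite tame extension of $\breve K$ embeds isometrically into $\mathbb A^+$, by $\varpi^{1/e}\mapsto\eta^{1/e}(1+\xi)^{1/e}$.

We define graded rings, which make sense for any $\bar k$-algebra $\bar R$:
$$\mathsf L=\bigoplus_{a\in\mathbf Q}\eta^a\bar R((\xi)),\qquad\mathsf L^+=\bigoplus_{a\in\mathbf Q}\eta^a\bar R[[\xi]],$$
$$\mathsf P=\bigoplus_{a\in\mathbf Q}\eta^a\{f\in\bar R[u^{\pm1},\xi^{-1}]\mid\deg f\le a\le\operatorname{ord}_0f\}.$$
Here $\deg$ is the order of the pole at $u=\infty$. The natural map $\operatorname{gr}\mathbb A\to\mathsf L$ identifies $\operatorname{gr}(\mathbb A/\mathbb A^+)$ with $\mathsf L/\mathsf L^+$.

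The ring $\mathsf P$ contains $\bar R\otimes\operatorname{gr}K=\bar R[\varpi^{\pm1}]$, where $\varpi=\eta u$. It has two retractions $\mathrm{ev}_0$ and $\mathrm{ev}_\infty$ onto this subring. They send $\eta^af$ to $\varpi^a$ times the coefficient of $u^a$ in the expansion of $f$ at $0$ and at $\infty$, and they vanish in non-integral degrees. The kernel of $\mathrm{ev}_\infty$ in degree $a$ is $\eta^au^{\lceil a\rceil}\xi^{-1}\bar R[\xi^{-1}]$. Therefore
$$\mathsf L=\mathsf L^+\oplus\ker(\mathrm{ev}_\infty). \tag{1.2}$$
Let $\sigma$ be the $q$-th power map of $\bar R$, and put $\mathsf B=\{f\in\mathsf P\mid\mathrm{ev}_0f=\sigma(\mathrm{ev}_\infty f)\}$. For $z,c\in\bar R$ we have
$$z+c/\xi\in\mathsf B\iff z^q-z=-c. \tag{1.3}$$

**Lemma 1.1.** *For each $a\in\mathbf Q$, the sequence*
$$0\to\underline K(S)_{\ge a}\to(B_e)_{\ge a}\to\mathbb A_{\ge a}/\mathbb A^+_{\ge a}\to0$$
*is exact. Moreover $\operatorname{gr}B_e=\mathsf B$.*

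*Proof.* Without the valuations, this is the fundamental exact sequence [FS, II.2.5].

Suppose first that $R$ is an algebraically closed field. Let $f\in B_e$ have valuation $a'\in\mathbf R$. For large $N$, the function
$$F=f\cdot(1-u^{-1})^N\cdot\phi^{-1}(1-u)^N$$
is holomorphic on $Y_{[1,q]}$, and $v_s(F)=v_s(f)$ there. Since $v_s(F)$ is concave in $s$ and $v_{qs}(f)=v_s(f)$, we get $v_s(f)\ge a'$ for all $s$.

Let $\bar f$ be the reduction of $f/[c]$, where $v(c)=a'$. For $s$ near $1$ we have $v_s(f)=a'+(s-1)(a'-j)$, where $j=\deg\bar f$ if $s>1$ and $j=\operatorname{ord}_0\bar f$ if $s<1$. Hence $\deg\bar f\le a'\le\operatorname{ord}_0\bar f$.

If $a'\in\mathbf Z$, then $\varpi^{-a'}F$ is power-bounded on $Y_{[1,q]}$, whose reduction consists of two lines meeting in a node. On the branch $s=1$, the value at the node is $\varpi^{-a'}\mathrm{ev}_\infty f$. Transporting the other branch by $\phi$ shows that the $q$-th power of this value is $\varpi^{-a'}\mathrm{ev}_0f$. Thus $\operatorname{gr}B_e\subset\mathsf B$. For general $R$, this inclusion follows by checking at points.

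Now let $f\in B_e$ have polar part of valuation at least $a$. Suppose that $v(f)<a$ at some point of $S$. There $\bar f$ has no pole at $u=1$. By the above, $v(f)$ is an integer and the leading term of $f$ lies in $\operatorname{gr}K$. After finitely many subtractions, we find $c\in K$ with $v(f-c)\ge a$ at this point. At nearby points $v(f-c)>\lceil a\rceil-1$, so the same argument gives $v(f-c)\ge a$ there. As $S$ is totally disconnected, the exactness follows.

Finally, $\operatorname{gr}B_e$ surjects onto $\mathsf L/\mathsf L^+$, and it contains $\mathsf B\cap\mathsf L^+=\operatorname{gr}\underline K(S)$. So it equals $\mathsf B$. ∎

### 1.3. Supercuspidal representations

Following Yu [Yu], we fix:

- tame twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^m=G$, with $m\ge1$ and $Z(G^0)/Z(G)$ anisotropic;
- a vertex $x$ of the building of $G^0$, and rational numbers $0<r_0<\dots<r_{m-1}$;
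- for $i<m$, a character $\theta_i$ of $D_i(K)$ of depth $r_i$, where $D_i=G^i/G^i_{\rm der}$, whose pull-back to $G^i(K)$ is $G^{i+1}$-generic.

Requiring $\theta_i$ to come from $D_i$ is no restriction when $p\nmid|\pi_1(G_{\rm der})|$ (see [Ka2, §3.5]).

Choose a maximal torus $T\subset G^0$, split by a finite tame Galois extension $L/K$ with group $\Gamma$, whose apartment over $L$ contains $x$. Let $\Phi^i$ be the set of roots of $G^i$, and put $\Phi=\Phi^m$. Take Chevalley parametrizations $e_\alpha$ of the root groups, with coroot vectors $H_\alpha$. The *depth* of $e_\alpha(a)$ is $v(a)+\alpha(x)$. The depth of an element $t$ of a split torus is $\min_\chi v(\chi(t)-1)$.

On $D_i(K)_{r_i}$ we have $\theta_i=\psi\circ X_i$ through the Moy–Prasad isomorphism, for some $X_i\in(\operatorname{Lie}D_i)^*$ of depth $-r_i$. Genericity includes the condition
$$v(X_i(H_\alpha))=-r_i\qquad(\alpha\in\Phi^{i+1}\setminus\Phi^i). \tag{1.4}$$
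For $\alpha\in\Phi$, put $r_\alpha=r_i$ for the least $i\ge0$ with $\alpha\in\Phi^{i+1}$.

Let $A$ be a complete valued $K$-algebra, and put $A_L=A\otimes_KL$. Let $T_*\subset T(A_L)$ consist of the elements of depth $\ge r_0$ whose image in $D_i$ has depth $\ge r_i$ for all $i<m$. We define subgroups of $G(A_L)$ by the following generators.

| Group | Torus elements | Depth of $e_\alpha(a)$ |
|---|---|---|
| $N_i$ $(i<m)$ | depth $\ge r_i/2$ | $\ge\max(r_\alpha,r_i)/2$ |
| $J$ | $T_*$ | $\ge r_\alpha/2$ |
| $J^+$ | $T_*$ | $>r_\alpha/2$ |

If $i\alpha+j\beta$ is a root, then $r_{i\alpha+j\beta}\le\max(r_\alpha,r_\beta)$. Also, $\alpha^\vee(1+a)\in T_*$ whenever $v(a)\ge r_\alpha$. So the Chevalley relations give the following.

- Each group is the product, in any order, of its torus part and its root parts.
- We have $N_i=G^{i+1}_{x,r_i/2}\cdots G^m_{x,r_{m-1}/2}$, and $J^+\subset J\subset N_0$.
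- There is a homomorphism $\lambda\colon J^+\to\operatorname{gr}_0A_L$ that is trivial on the root parts and equals $\sum_iX_i$ on $T_*$.
- The group $N_0$ normalizes $J^+$ and preserves $\lambda$.

We define the $A$-points of these groups as the $\Gamma$-invariants. Since $\mathcal O_L$ contains an element of trace $1$, taking invariants is exact on the subquotients of their Moy–Prasad filtrations. For $A=\mathbb A$ or $B_e$, we put $N(A)=G(A)\cap N(\widehat{\mathbb A})$ for each of these groups $N$.

Put $\mathcal K=G^0(K)_xN_0(K)$. Yu attaches to the datum a character $\hat\theta$ of $G^0(K)_{x,0+}J^+(K)$, which equals $\prod\theta_i$ on the first factor and $\psi\circ\lambda$ on the second. A *type* is an irreducible representation $\kappa$ of $\mathcal K$ on which this subgroup acts by $\hat\theta$.

If $G^0=T$, then $\mathcal K=T(K)J(K)$, and every element of $G(K)$ that intertwines $\hat\theta$ lies in $\mathcal K$ [Yu, Proposition 4.1 and Theorem 9.4]. These two results do not involve Weil representations and allow $p=2$ (cf. [FiS]). Hence $\pi=\operatorname{c-Ind}_{\mathcal K}^{G(K)}\kappa$ is irreducible and supercuspidal. We say that $\pi$ is *of totally ramified type* if $G^0=T$ and $T/Z(G)$ is anisotropic over $\breve K$.

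Over $\mathbb A^+$ the torus $T$ is split. When we work with germs at $\infty$, we rescale $e_\alpha$ by $\eta^{-\alpha(x)}$, so that the depth of $e_\alpha(a)$ is $v(a)$. We write $G^i(\mathcal O)$ for the points of the resulting Chevalley model.

### 1.4. Small modifications

Let $N$ be one of $N_i$, $J$ and $J^+$.

**Proposition 1.2.** *We have $N(\mathbb A)=N(\mathbb A^+)\,N(B_e)$ and $N(\mathbb A^+)\cap N(B_e)=\underline{N(K)}(S)$.*

*Proof.* The second assertion follows from $B_e\cap\mathbb A^+=\underline K(S)$.

Let $\widehat B_e$ be the closure of $B_e$ in $\widehat{\mathbb A}$. Completing the sequence of Lemma 1.1 gives
$$\widehat{\mathbb A}_{\ge a}=\mathbb A^+_{\ge a}+(\widehat B_e)_{\ge a},\qquad\widehat B_e\cap\mathbb A^+=\underline K(S).$$
By subtracting polar parts, we also get $\widehat B_e\cap\mathbb A=B_e$.

Let $\gamma\in N(\mathbb A)$. If $N=J^+$, replace its strict inequalities by slightly stronger non-strict ones that $\gamma$ satisfies. Put $N^a=N\cap G_{x,a}$ and $\epsilon=r_0/2$, so that $N=N^\epsilon$. For $a\ge\epsilon$, the quotient $N^a/N^{a+\epsilon}$ is the corresponding subquotient of the Lie algebra. By the first displayed equality and tame descent, every element of $N^a(\widehat{\mathbb A})$ can be moved into $N^{a+\epsilon}(\widehat{\mathbb A})$ by multiplying on the left by $N^a(\mathbb A^+)$ and on the right by $N^a(\widehat B_e)$.

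Iterating and passing to the limit, we find $j\in N(\mathbb A^+)$ with $j\gamma\in N(\widehat B_e)$. Since $j\gamma\in G(\mathbb A)$, it lies in $N(B_e)$. ∎

**Corollary 1.3.** *For $g\in\mathcal M_b(S)$, put $N_g=L^+G\cap g^{-1}N(\mathbb A)g$. Then $\mathcal M_b\cap N(\mathbb A^+)\,g\,N_g$ is an $N(K)$-torsor over $\pi_{\rm GM}(g)N_g$. If $g=hl$, where $l\in L^+G$ and $h$ normalizes $N(\mathbb A)$, then $N_g=l^{-1}N(\mathbb A^+)l$.*

*Proof.* For $n\in N_g$, there is $j\in N(\mathbb A^+)$ with $jgng^{-1}\in N(B_e)$. Then $jgn$ is a point of $\mathcal M_b$ with period $\pi_{\rm GM}(g)n$. Two such points with the same period differ by an element of $G(K)\cap N(\mathbb A)=N(K)$. The last assertion follows from $N(\mathbb A)\cap L^+G=N(\mathbb A^+)$. ∎

## 2. Reductions of affinoids

Let $\Omega\subset X_*(T)$ be the set of cocharacters in the class $\mu$. For $\nu\in\Omega$, put $\Phi_\nu=\{\alpha\mid\langle\alpha,\nu\rangle=1\}$, a set of $d$ roots, and
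$$e_\nu(w)=\prod_{\alpha\in\Phi_\nu}e_\alpha(w_\alpha),\qquad e_{-\nu}(y)=\prod_{\alpha\in\Phi_\nu}e_{-\alpha}(y_\alpha).$$
The factors in each product commute. The points $e_\nu(w)\nu(\xi)L^+G$ and $L^+G\,\nu(\xi)e_{-\nu}(y)$ depend only on $w$ and $y$ modulo $\xi$. They give the standard charts of $\mathrm{Fl}_{\rm HT}$ and $\mathrm{Fl}_{\rm GM}$.

In Sections 2–4, we assume that $\pi$ is of totally ramified type.

### 2.1. Construction of affinoids

Modifying the trivial $T$-bundle by $\nu(\xi)$ gives an element $b\in T(\breve K)$ and a modification of $T$-bundles $g_\nu\in\mathcal M_b(C)$. This is a *CM point*. As $T$ is elliptic, $b$ is basic in $G$. Its Kottwitz invariant in $G$ is independent of $\nu$, so we identify the spaces $\mathcal M_b$ for the various $\nu$.

The torus $T$ is also a maximal torus of $G_b$, with the same roots. So the datum transfers to $G_b$. We denote the resulting objects by $J_b$, $\mathcal K_b$ and so on. They depend on $\nu$. Under $G_{b,\breve K}=G_{\breve K}$, the point attached to $T\subset G_b$ is again $x$, because the building of $T/Z(G)$ over $\breve K$ is a point. In particular $J_b(\mathbb A)=J(\mathbb A)$.

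**Lemma 2.1.** *We have $g_\nu=\nu(\xi)t_0$, with $t_0\in T(B_{\rm dR}^+)$ and $\alpha(t_0)\in\mathcal O^\times$ for all roots $\alpha$. In particular, $g_\nu$ normalizes $J(\mathbb A)$ and $J^+(\mathbb A)$ and preserves $\lambda$.*

*Proof.* Write $L\breve K=\breve K(\varpi^{1/e})$. The $\alpha(g_\nu)$ are meromorphic functions on the base change of $Y_{[1,1]}$ to this field. That circle has coordinate $u^{1/e}$, and its Gauss valuation is multiplicative and invariant under inertia. So $\alpha\mapsto v(\alpha(g_\nu))$ is an inertia-invariant homomorphism $\mathbf Z\Phi\to\mathbf R$. It vanishes because $T/Z(G)$ is anisotropic over $\breve K$. Hence $\alpha(t_0)^{\pm1}\in\mathcal O[1/\xi]\cap B_{\rm dR}^+=\mathcal O$. ∎

We put
$$\mathcal X_\nu=\mathcal M_b\cap J(\mathbb A^+)\,g_\nu\,J(\mathbb A^+),\qquad n(y)=\prod_{\alpha\in\Phi_\nu}e_{-\alpha}\bigl(\eta^{r_\alpha/2}y_\alpha/\xi\bigr).$$
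By the product decomposition of $J$, a point $g$ lies in $\mathcal X_\nu$ if and only if
$$gg_\nu^{-1}\in J(\mathbb A^+)\,n(y)\quad\text{for some }y\in\mathcal O^d. \tag{2.1}$$
The coordinates $y\bmod\xi$ identify $\Delta_\nu=\pi_{\rm GM}(g_\nu)J(\mathbb A^+)$ with the closed unit polydisc. On the other side, put
$$\Delta'_\nu=J(\mathbb A^+)\pi_{\rm HT}(g_\nu)=\{e_\nu(w)\nu(\xi)L^+G\mid v(w_\alpha)\ge r_\alpha/2\}.$$

**Proposition 2.2.** *The space $\mathcal X_\nu$ is a $J(K)$-torsor over $\Delta_\nu$ and a $J_b(K)$-torsor over $\Delta'_\nu$.*

*Proof.* By Lemma 2.1, we can apply Corollary 1.3 with $l=1$ to $(G,g_\nu)$ and to $(G_b,g_\nu^{-1})$. ∎

Let $U$ be the kernel of $\lambda\colon J^+(K)\to k$, a compact open subgroup of $G(K)$. We define $\mathcal U_\nu$ to be the part of $U\backslash\mathcal X_\nu$ above the affinoid polydisc $\{|y_\alpha|\le1\}\subset\Delta_\nu$. It is finite étale over that polydisc. Hence it is an open affinoid in $U\backslash\mathcal M_b$.

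### 2.2. Formal models of affinoids

Let $\mathsf S$ be a $\mathbf Q$-graded $\operatorname{gr}K$-algebra, and put $\mathsf S_L=\mathsf S\otimes_{\operatorname{gr}K}\operatorname{gr}L$. Consider the central extension of $\bigoplus_\alpha(\mathsf S_L)_{r_\alpha/2-\alpha(x)}$ by $(\mathsf S_L)_0$ generated by lifts $e_\alpha$ of the summands, in which the only non-trivial commutators are
$$[e_\alpha(a),e_{-\alpha}(a')]=X_i(H_\alpha)\,aa'\qquad(\alpha\in\Phi^{i+1}\setminus\Phi^i). \tag{2.2}$$
Its $\Gamma$-invariants form a central extension
$$1\to\mathsf S_0\to\mathcal H(\mathsf S)\to\mathcal V(\mathsf S)\to1.$$
The Chevalley relations show that $J(A)/\ker\lambda=\mathcal H(\operatorname{gr}A)$ for complete $A$.

Evaluating on $\bar R\otimes\operatorname{gr}K$ for $k$-algebras $\bar R$, we obtain an algebraic group $\mathsf H$ over $k$. It is a central extension of a vector group $\mathsf V$ by $\mathbf G_a$. We have $\mathsf H(k)=J(K)/U$ and $\mathsf V(k)=J(K)/J^+(K)$. By (1.4), the commutator pairing on $\mathsf V$ is non-degenerate. For epipelagic $\pi$, the depth is the first positive jump of the filtration at $x$, and so $\mathsf V=0$.

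Apply (1.2) first to $\mathcal V$ and then to the center. For each $y\in\bar R^d$, this gives a unique element
$$\gamma_y\in\mathcal H(\mathsf P)\cap\mathcal H(\mathsf L^+)n(y)\quad\text{with}\quad\mathrm{ev}_\infty\gamma_y=1.$$
Define $F_\nu\colon\mathbf A^d_{\bar k}\to\mathsf H_{\bar k}$ by $F_\nu(y)=\mathrm{ev}_0\gamma_y$. It is equivariant for $\mathbf G_m$, acting with weight $1$ on $y$ and on the root groups and with weight $2$ on the center. In particular, it is a quadratic form $Q_\nu$ if $\mathsf V=0$.

**Theorem 2.3.** *The affinoid $\mathcal U_\nu$ has a smooth formal model with special fiber*
$$\mathsf X_\nu=\{(y,h)\in\mathbf A^d\times\mathsf H\mid h^{-1}\sigma(h)=F_\nu(y)\}.$$
*The map $(y,h)\mapsto h\gamma_y$ identifies $\mathsf X_\nu(\bar R)$ with*
$$\mathcal H(\mathsf B)\cap\mathcal H(\mathsf L^+)\cdot g_\nu\mathcal H(\mathsf L^+)g_\nu^{-1}, \tag{2.3}$$
*and the reduction map sends $g$ to the class of $gg_\nu^{-1}$.*

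*Proof.* The second set in (2.3) is the disjoint union of the cosets $\mathcal H(\mathsf L^+)n(y)$. The elements of $\mathcal H(\mathsf P)$ in such a coset are the $h\gamma_y$ with $h\in\mathsf H(\bar R)$. The values of $h\gamma_y$ at $\infty$ and at $0$ are $h$ and $hF_\nu(y)$. So it lies in $\mathcal H(\mathsf B)$ if and only if $\sigma(h)=hF_\nu(y)$. This proves the description (2.3).

By Lang's theorem, $\mathsf X_\nu\to\mathbf A^d$ is a finite étale $\mathsf H(k)$-torsor. It lifts uniquely to a torsor $\mathfrak X_\nu$ over $\operatorname{Spf}\mathcal O_C\langle y\rangle$. By Hensel's lemma, the points of the generic fiber of $\mathfrak X_\nu$ above $y$ are the points of $\mathsf X_\nu(\bar R)$ above the reduction of $y$.

For $g\in\mathcal X_\nu$, we have $gg_\nu^{-1}\in J(B_e)$. By Lemma 1.1 and (2.1), its class is a point of (2.3) above the reduction of $\pi_{\rm GM}(g)$. This defines a map from $\mathcal U_\nu$ to the generic fiber of $\mathfrak X_\nu$. It is a map of $\mathsf H(k)$-torsors over the polydisc, hence an isomorphism. ∎

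## 3. Group action on the reductions

Conjugation by $g_\nu$ is an isomorphism $G_b\otimes B_e\to G\otimes B_e$. It is the identity on $T$, and by Lemma 2.1 it multiplies the root coordinates by units that preserve depths. So it induces $\mathcal H_b(\mathsf B)\simeq\mathcal H(\mathsf B)$ for every $\bar k$-algebra $\bar R$, and this is the identity on the centers. By (2.3), the map
$$\gamma\mapsto g_\nu^{-1}\gamma^{-1}g_\nu \tag{3.1}$$
identifies $\mathsf X_\nu$ with the variety attached to $(G_b,g_\nu^{-1})$. The vector groups $\mathsf V$ and $\mathsf V_b$ become equal over $\bar k$, so $|\mathsf V_b(k)|=|\mathsf V(k)|$.

**Proposition 3.1.**

1. *The groups $J(K)$ and $J_b(K)$ act on $\mathsf X_\nu$ through $\mathsf H(k)$ and $\mathsf H_b(k)$. Their centers $k$ act by the same translations.*
2. *The map $g\mapsto t^{-1}gt$ preserves $\mathcal X_\nu$ for $t\in T(K)$. On $\mathsf X_\nu$, it multiplies the $\alpha$-coordinate of $\gamma$ by the reduction of $\alpha(t)^{-1}$. This action of $T(K)$ is trivial on $T(K)_{0+}$ and factors through a finite group of order prime to $p$.*
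3. *We have $\mathcal K\backslash\pi_{\rm HT}^{-1}(\Delta'_\nu)=\Delta_\nu\times^{\mathcal K_b}G_b(K)$.*

*Proof.* These actions preserve $\mathcal X_\nu$ by its definition. A quasi-compact open subspace is determined by its $C$-points, so they preserve $\mathcal U_\nu$ and act on its canonical reduction. On $\gamma=gg_\nu^{-1}$ they are left multiplication, right multiplication by $g_\nu J_b(K)g_\nu^{-1}$, and conjugation. This gives 1 and 2.

By Proposition 2.2, we have $\pi_{\rm HT}^{-1}(\Delta'_\nu)=\mathcal X_\nu\times^{J_b(K)}G_b(K)$. We also have $\mathcal K\mathcal X_\nu=\mathcal X_\nu\mathcal K_b$ and $\mathcal K\backslash\mathcal K\mathcal X_\nu=\Delta_\nu$. This gives 3. ∎

Let $W_\nu\subset W_E$ be the stabilizer of $\nu$. Each of its elements fixes $\pi_{\rm HT}(g_\nu)$, so it fixes $g_\nu$ after composition with a unique element of $G_b(K)$. The Gauss valuation is canonical and $J$, $J_b$ are defined over $K$. Hence this composite preserves $\mathcal X_\nu$ and acts semilinearly on $\mathsf X_\nu$.

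## 4. Cohomology of the reductions

Let $\mathsf W=\mathsf X_\nu/k$ be the quotient by the center. By (2.3), it is the commutative group scheme of those $Z\in\mathcal V(\mathsf B)$ whose $\alpha$-coordinate at $\xi=0$ has at most a simple pole for $\alpha\in-\Phi_\nu$ and is regular otherwise.

For $\alpha\in\Phi_\nu$, let $\eta^{r_\alpha/2}y_\alpha(Z)$ be the residue of the $(-\alpha)$-coordinate, and let $\eta^{r_\alpha/2}w_\alpha(Z)$ be the value of the $\alpha$-coordinate. By Theorem 2.3, $y\colon\mathsf W\to\mathbf A^d$ is a finite étale surjective homomorphism with kernel $\mathsf V(k)$. Under (3.1), the coordinates $w$ become the residues for $(G_b,g_\nu^{-1})$, up to non-zero constants. So $w\colon\mathsf W\to\mathbf A^d$ is a finite étale surjective homomorphism with kernel $\mathsf V_b(k)$.

Let $\mathcal L$ be the rank one local system on $\mathsf W$ attached to $\mathsf X_\nu$ and $\psi$. We write $\mathcal L_\psi(f)$ for the Artin–Schreier sheaf of a function $f$.

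**Lemma 4.1.** *There are constants $\epsilon_\alpha\in\bar k^\times$ such that, with $B(Z,Z')=\sum_{\alpha\in\Phi_\nu}\epsilon_\alpha y_\alpha(Z)w_\alpha(Z')$, we have*
$$\mathcal L(Z+Z')\simeq\mathcal L(Z)\otimes\mathcal L(Z')\otimes\mathcal L_\psi(B(Z,Z'))$$
*on $\mathsf W\times\mathsf W$. If $\mathsf V=0$, then $Q_\nu$ is non-degenerate.*

*Proof.* Take points $\gamma=jn(y)$ and $\gamma'=j'n(y')$ of (2.3) above $Z$ and $Z'$, with $j,j'\in\mathcal H(\mathsf L^+)$. By (2.2) and (1.4), the commutator of $n(y)$ and $j'$ is central with polar part $B(Z,Z')/\xi$, where $B$ has the stated form. So $\gamma\gamma'$ differs from a point of $\mathsf X_\nu$ above $Z+Z'$ by an element of $\mathsf B_0$ with this polar part. The first claim follows from (1.3), after adjusting the sign of $B$.

If $\mathsf V=0$, then $y$ and $w$ are isomorphisms. They are $\mathbf G_m$-equivariant, so $w\circ y^{-1}$ is linear. Apply the same computation to $\gamma_y\gamma_{y'}$ and evaluate at $0$. It shows that the polar form of $Q_\nu$ is $\pm B$, which is non-degenerate. ∎

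**Proposition 4.2.** *The map $H^*_c(\mathsf W,\mathcal L)\to H^*(\mathsf W,\mathcal L)$ is an isomorphism. This cohomology lies in degree $d$. It has dimension $|\mathsf V(k)|$ and is irreducible under $\mathsf H(k)\times\mathsf H_b(k)$.*

*Proof.* We imitate the classical computation of the absolute value of a Gauss sum. By Lemma 4.1, the automorphism $(Z,Z')\mapsto(Z+Z',Z')$ pulls $\mathcal L\boxtimes\mathcal L^{-1}$ back to $\mathcal L(Z)\otimes\mathcal L_\psi(B(Z,Z'))$.

Push this sheaf forward along the first projection. Up to a shift, the result is $\mathcal L$ tensored with the pull-back under $y$ of the Fourier transform of $w_*\overline{\mathbf Q}_\ell$. The $!$- and $*$-versions of the Fourier transform agree [La, Théorème 1.3.1.1], so the two pushforwards agree.

The sheaf $w_*\overline{\mathbf Q}_\ell$ is a sum of $|\mathsf V_b(k)|$ multiplicative rank one local systems on $\mathbf A^d$, that is, of Artin–Schreier sheaves of linear forms. Therefore the pushforward has finite support, lies in degree $2d$, and has total dimension $|\mathsf V(k)|\,|\mathsf V_b(k)|=|\mathsf V(k)|^2$.

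By the Künneth formula, the tensor product of the maps $H^*_c\to H^*$ for $\mathcal L$ and for $\mathcal L^{-1}$ is an isomorphism of non-zero spaces. So each map is an isomorphism. As $\mathsf W$ is smooth and affine, each cohomology lies in degree $d$.

Each is a representation of $\mathsf H(k)\times\mathsf H_b(k)$ with non-trivial central characters. The irreducible such representations have dimension $|\mathsf V(k)|$. Comparing with the total dimension finishes the proof. ∎

By smoothness of the formal model and the comparison theorems in [Hu], we have
$$\kappa_\nu:=H^d(\Delta_\nu,\mathcal L_\kappa)=\bigl(H^d_c(\mathsf X_\nu)\otimes\kappa\bigr)^{J(K)}, \tag{4.1}$$
and there is no cohomology in other degrees. The group $\mathcal K_b$ acts on $\kappa_\nu$.

**Corollary 4.3.** *The representation $\kappa_\nu$ is a type for the transferred datum. It is the unique such type satisfying*
$$\operatorname{tr}\kappa(t^{-1})\cdot\operatorname{tr}\kappa_\nu(t)=(-1)^{\#\{\alpha\in\Phi_\nu\,\mid\,\overline{\alpha(t)}\ne1\}}\,|\mathsf V(k)^t|\qquad(t\in T(K)). \tag{4.2}$$
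*In particular, $\pi_\nu=\operatorname{c-Ind}_{\mathcal K_b}^{G_b(K)}\kappa_\nu$ is irreducible and supercuspidal of totally ramified type.*

*Proof.* The group $T(K)$ acts on the $p$-group $\mathsf H(k)$ through a group of order prime to $p$. So the irreducible representation of $\mathsf H(k)$ with central character $\psi$ extends to $T(K)\ltimes\mathsf H(k)$. Since $T(K)$ is abelian, every type is irreducible on $J(K)$, and any two types differ by a character of $T(K)$. The same holds for $G_b$.

By Propositions 4.2 and 3.1, $\kappa_\nu$ is irreducible on $J_b(K)$, and $T(K)_{0+}J_b^+(K)$ acts on it by $\hat\theta$. So it is a type. Moreover $H^d_c(\mathsf W,\mathcal L)\simeq\kappa^\vee\otimes\kappa_\nu$. Hence the left side of (4.2) is the trace of $t$ on this space.

The automorphism $t$ of $\mathsf X_\nu$ has order prime to $p$ and commutes with the center $k$. By [DL, Theorem 3.2], for $c\in k$ the alternating trace of $tc$ on $H^*_c(\mathsf X_\nu)$ equals that of $c$ on $H^*_c(\mathsf X_\nu^t)$. The fixed locus $\mathsf X_\nu^t$ is defined in the same way as $\mathsf X_\nu$, using only the roots with $\overline{\alpha(t)}=1$. This set of roots is stable under $\Gamma$ and $-1$, so the proof of Proposition 4.2 applies to it. The $\psi$-part of its cohomology therefore has dimension $|\mathsf V(k)^t|$ and lies in degree $\#\{\alpha\in\Phi_\nu\mid\overline{\alpha(t)}=1\}$. This proves (4.2).

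Uniqueness follows because the right side of (4.2) never vanishes. ∎

## 5. Vanishing outside the affinoids

In this section, the datum of Subsection 1.3, the type $\kappa$ and the element $b\in G(\breve K)$ are arbitrary. For $0\le i\le m$, define a closed subspace of $\mathrm{Fl}_{\rm HT}$ by
$$\mathfrak D_i=\bigcup_{\nu\in\Omega}\bigl\{e_\nu(w)\nu(\xi)L^+G\bigm|v(w_\alpha)\ge0\text{ for all }\alpha,\ \ v(w_\alpha)\ge r_\alpha/2\text{ for }\alpha\notin\Phi^i\bigr\}.$$
The integral points of the standard charts cover a flag variety. Applying this to $G$, we get $\mathfrak D_m=\mathrm{Fl}_{\rm HT}$. Applying it to $G^i$ for $i<m$, and using that $G^i(\mathcal O)$ normalizes $N_i(\mathbb A^+)$, we get
$$\mathfrak D_i=\bigcup_\nu N_i(\mathbb A^+)\,G^i(\mathcal O)\,\nu(\xi)L^+G.$$
Hence each $\mathfrak D_i$ is stable under $N_0(\mathbb A^+)$ and under $\mathcal K$. Put $M_i=\mathcal K\backslash\pi_{\rm HT}^{-1}(\mathfrak D_i)$.

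**Theorem 5.1.** *With coefficients modulo $\ell^n$, restriction gives an isomorphism*
$$R\Gamma_c(\mathcal K\backslash\mathcal M_b,\mathcal L_\kappa)\xrightarrow{\sim}R\Gamma_c(M_0,\mathcal L_\kappa).$$

*Proof.* Fix $i<m$, and put $M'=M_{i+1}\setminus M_i$ and $N=N_i$. We show that $R\Gamma_c(M',\mathcal L_\kappa)=0$.

*Step 1: a family of polydiscs.* A point $g$ above $M'$ can be written v-locally as
$$g=hl,\qquad h=e_\nu(w)\nu(\xi),\qquad l\in L^+G,$$
with $w_\alpha\in\mathcal O$, and $v(w_\alpha)\ge r_\alpha/2$ for $\alpha\notin\Phi^{i+1}$. The element $h$ lies in $N(\mathbb A^+)G^{i+1}(\mathcal O[1/\xi])$, so it normalizes $N(\mathbb A)$. By Corollary 1.3,
$$\Delta(g):=\pi_{\rm GM}(g)N_g=\{L^+G\,\nu(\xi)e_{-\nu}(y)\,l\mid v(y_\alpha)\ge\max(r_\alpha,r_i)/2\}$$
is a closed polydisc. It depends only on $\mathcal Kg$, because $\mathcal K$ normalizes $N(\mathbb A)$.

Let $\mathcal R\subset M'\times\mathrm{Fl}_{\rm GM}$ be the space of pairs $(\mathcal Kg,y)$ with $y\in\Delta(g)$. The projection $f_1\colon\mathcal R\to M'$ is v-locally a product with a closed polydisc. So it is proper with acyclic fibers.

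For $y\in\Delta(g)$, Corollary 1.3 gives a point $g(y)\in N(\mathbb A^+)gN_g$ with period $y$, unique up to $N(K)\subset\mathcal K$. Its Hodge–Tate period is an $N(\mathbb A^+)$-translate of that of $g$, so it lies above $M'$. We have $N_{g(y)}=N_g$ and $g\in N(\mathbb A^+)g(y)N_g$. Therefore
$$(\mathcal Kg,y)\mapsto(\mathcal Kg(y),\pi_{\rm GM}(g))$$
is an involution of $\mathcal R$. Its composite $f_2$ with $f_1$ is again proper with acyclic fibers. We obtain
$$R\Gamma_c(M',\mathcal L_\kappa)=R\Gamma_c(\mathcal R,f_2^*\mathcal L_\kappa)=R\Gamma_c(M',Rf_{1*}f_2^*\mathcal L_\kappa).$$
By proper base change, it remains to prove $R\Gamma(\Delta(g),\mathcal F)=0$ for a geometric point $g$, where $\mathcal F$ is the restriction of $f_2^*\mathcal L_\kappa$.

*Step 2: a direction in which the phase is linear.* Take the $w_\alpha$ to be Teichmüller lifts. Write $e_\nu(w)=a_2a_0a_1$, where $a_0$, $a_1$ and $a_2$ collect the roots in $\Phi^i$, in $\Phi^{i+1}\setminus\Phi^i$ and outside $\Phi^{i+1}$. Then $a_0\in G^i(\mathcal O)$ and $a_2\in N(\mathbb A^+)$.

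Among the roots occurring in $a_1$, choose $\beta$ with $\delta=v(w_\beta)$ minimal. Since $g$ is not above $M_i$, we have $0\le\delta<r_i/2$. Choose $c$ in the tilted residue field with $v(c)=r_i-\delta$. Let $z$ be the coordinate of the tilted closed unit disc $\mathbb D$, and define
$$\tau\colon\Delta(g)\times\mathbb D\to\Delta(g)$$
by adding $(cz)^\sharp$ to $y_\beta$.

Write $g(y)=j\,h\,e_{-\nu}(y)\,l$ with $j\in N(\mathbb A^+)$. Then $\tau(y,z)=L^+G\cdot\gamma\,g(y)$, where
$$\gamma=(ja_2)\,a_0\,\gamma_1\,a_0^{-1}\,(ja_2)^{-1},\qquad\gamma_1=a_1\,e_{-\beta}([cz]/\xi)\,a_1^{-1}.$$
We claim that $\gamma\in J^+(\mathbb A)$, and that $\lambda(\gamma)$ has polar part $\epsilon\bar z/\xi$ for a non-zero constant $\epsilon$.

The element $\gamma_1$ lies in $G^{i+1}_{\rm der}$ and has depth $\ge r_i-\delta>r_i/2$. So we can compute it modulo depth $>r_i$ in the Lie algebra. Let $E_{-\beta}$ be the root vector. The vector $\operatorname{Ad}(a_1)E_{-\beta}-E_{-\beta}$ has valuation $\ge\delta$, and its component in $\operatorname{Lie}T$ is $w_\beta H_\beta$.

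Hence $\gamma_1$ lies in the intersection $P$ of $G^{i+1}_{\rm der}$ with the group generated by $G^i_{x,r_i}$ and the root elements of depth $>r_i/2$ for $\Phi^{i+1}\setminus\Phi^i$. The torus part of an element of $P$ has depth $\ge r_i$, and it has trivial image in $D_{i'}$ for $i'>i$. Thus $P\subset J^+$, and on $P$ only $X_i$ contributes to $\lambda$. It follows that
$$\lambda(\gamma_1)=X_i(H_\beta)\,w_\beta\,[cz]/\xi\quad\text{in }\operatorname{gr}_0\mathbb A.$$
By (1.4), this has polar part of the required form. Conjugation by $a_0$ preserves $P$ and $X_i$. Conjugation by $ja_2\in N_0(\mathbb A)$ preserves $J^+$ and $\lambda$. This proves the claim.

*Step 3: conclusion.* By Proposition 1.2, there is $\gamma'\in J^+(B_e)\cap J^+(\mathbb A^+)\gamma$, unique up to $J^+(K)$. The points $\gamma'g(y)$ and $g(\tau(y,z))$ have the same period, and both lie in $N_0(\mathbb A)g$. So they have the same image in $M'$.

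The group $J^+(K)$ acts on $\kappa$ by $\psi\circ\lambda$. Therefore $\tau^*\mathcal F$ is the tensor product of the pull-back of $\mathcal F$ with the rank one sheaf attached to the $k$-torsor of the values $\lambda(\gamma')$. These values are the elements of $\mathsf B_0$ with polar part $\epsilon\bar z/\xi$. By (1.3),
$$\tau^*\mathcal F\simeq\mathcal F\boxtimes\mathcal L_\psi(\pm\epsilon z).$$
The Artin–Schreier sheaf on the right has no cohomology on $\mathbb D$. On the other hand, $\tau$ is the first projection composed with an automorphism of $\Delta(g)\times\mathbb D$. Hence
$$R\Gamma(\Delta(g),\mathcal F)=R\Gamma(\Delta(g)\times\mathbb D,\tau^*\mathcal F)=0.\qquad∎$$

## 6. Realization of LLC and LJLC

### 6.1. Realization

**Theorem 6.1.** *Let $\pi=\operatorname{c-Ind}_{\mathcal K}^{G(K)}\kappa$ be of totally ramified type.*

1. *The complex (1.1) vanishes unless $b$ is in the basic class of Subsection 2.1. For this class, $H^i_c(\mathcal K\backslash\mathcal M_b,\mathcal L_\kappa)=0$ for $i\ne d$, and the affinoids $\mathcal U_\nu$ and their translates induce an isomorphism*
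$$\bigoplus_{\nu\in\Omega}\operatorname{c-Ind}_{\mathcal K_b}^{G_b(K)}\bigl(H^d_c(\mathsf X_\nu)\otimes\kappa\bigr)^{J(K)}=\bigoplus_{\nu\in\Omega}\pi_\nu\xrightarrow{\ \sim\ }H^d_c(\mathcal K\backslash\mathcal M_b,\mathcal L_\kappa).$$
2. *Each $\pi_\nu$ has Fargues–Scholze parameter $\varphi_\pi$. There are characters $\chi_\nu$ of $W_\nu$ such that*
$$H^d_c(\mathcal K\backslash\mathcal M_b,\mathcal L_\kappa)(d/2)\simeq\bigoplus_{\nu\in W_E\backslash\Omega}\pi_\nu\boxtimes\operatorname{Ind}_{W_\nu}^{W_E}\chi_\nu.$$
3. *We have $\bigoplus_{\nu\in W_E\backslash\Omega}\operatorname{Ind}_{W_\nu}^{W_E}\chi_\nu\simeq V_\mu\circ\varphi_\pi|_{W_E}$.*

*Proof of 1 and 2.* Here $\mathfrak D_0$ is the disjoint union of the $\Delta'_\nu$. By Proposition 2.2, it lies in the image of $\pi_{\rm HT}$ for the basic class. So $M_0$ is empty for all other classes, and Theorem 5.1 gives the vanishing.

For the basic class, Theorem 5.1 and Proposition 3.1 identify the cohomology with
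$$\bigoplus_\nu\operatorname{c-Ind}_{\mathcal K_b}^{G_b(K)}H^*(\Delta_\nu,\mathcal L_\kappa).$$
By (4.1), this is $\bigoplus_\nu\pi_\nu$ in degree $d$. The composite of the map in 1 with this identification is induced by the maps $H^d_c(\mathsf X_\nu)\to H^d(\mathsf X_\nu)$, as in Mieda's argument [Mi]. It is an isomorphism by Proposition 4.2.

Hecke operators commute with excursion operators, so $\pi_\nu$ has the parameter of $\pi$ (see [FS, IX.4 and IX.7]). The group $W_E$ permutes the $\Delta'_\nu$, and hence the summands $\pi_\nu$, through its action on $\Omega$. By Schur's lemma, $W_\nu$ acts on $\pi_\nu$ by a character. This proves 2. ∎

**Example 6.2.** Take the Lubin–Tate tower for $G=GL_n$ with $p\nmid n$. Let $T(K)$ be the multiplicative group of a totally ramified extension of degree $n$, and let $m=1$ and $r_0=1/n$. Then $\pi$ is simple supercuspidal, $\mathsf V=0$ and $d=n-1$.

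Non-degenerate quadratic forms of equal rank over $\bar k$ are equivalent. So $\mathsf X_\nu$ is the variety $z^q-z=\sum_{i\le j}y_iy_j$ of [IT1]. For a uniformizer $t$ of the extension, (4.2) reads $\kappa_\nu(t)=(-1)^{n-1}\kappa(t)$, which is the description of the LJLC in [IT1, §5.1]. The set $\Omega$ is a single Galois orbit, and $\varphi_\pi$ is the usual parameter [FS, IX.7.4].

### 6.2. Proof of Theorem 6.1.3

The argument of [FS, IX.7.4] compares irreducible constituents. We refine it to compare multiplicities. Write $V=V_\mu$ and $n=\dim V=|\Omega|$.

Let $\mathcal P$ be the set of isomorphism classes of sheaves $i_{b!}\pi'$ on $\operatorname{Bun}_G$, where $b$ is basic and $\pi'$ is a representation of $G_b(K)$ of totally ramified type. The equivalence $\operatorname{Bun}_G\simeq\operatorname{Bun}_{G_b}$ commutes with Hecke operators. Apply parts 1 and 2 to each $G_b$ and to $\mu^{\pm1}$. For $\Pi\in\mathcal P$, both $T_V\Pi$ and $T_{V^\vee}\Pi$ are then direct sums of $n$ members of $\mathcal P$, and
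$$F(\Pi)=\bigoplus_{\Pi'\in\mathcal P}\operatorname{Hom}(\Pi',T_V\Pi)$$
is a semisimple representation of $W_E$ of dimension $n$. For $\Pi=i_{1!}\pi$, it is the left side of 3.

Join $\Pi$ to $\Pi'$ if $\Pi'$ occurs in $T_V\Pi\oplus T_{V^\vee}\Pi$. This relation is symmetric, since the two operators are adjoint. For $V'\in\{V,V^\vee\}$, the isomorphism $T_VT_{V'}\simeq T_{V'}T_V$ respects the Weil action attached to $T_V$. It gives
$$\bigoplus_{\Pi'}F(\Pi')\simeq F(\Pi)^{\oplus n},$$
where $\Pi'$ runs over the $n$ summands of $T_{V'}\Pi$. So the multiplicity of a given irreducible representation in $F(\Pi)$ is a bounded integer-valued function equal to its average over neighbors. By the maximum principle, $F$ is constant on connected components.

Now take $\Pi=i_{1!}\pi$, and put $F=F(\Pi)$ and $F'=V\circ\varphi_\pi|_{W_E}$. For $j\ge1$, the group $\mathcal W_j=\mathfrak S_j\ltimes W_E^j$ acts on $T_{V^{\otimes j}}\Pi$ by [FS, IX.2]. So it acts on
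$$F_j=\bigoplus_{\Pi'\in\mathcal P}\operatorname{Hom}(\Pi',T_{V^{\otimes j}}\Pi).$$
By the preceding paragraph, $F_j\simeq F^{\boxtimes j}$ as a representation of $W_E^j$.

For $a\in\overline{\mathbf Q}_\ell[\mathcal W_j]$, consider the composite
$$\Pi\to T_{(V^\vee)^{\otimes j}}T_{V^{\otimes j}}\Pi\xrightarrow{\ a\ }T_{(V^\vee)^{\otimes j}}T_{V^{\otimes j}}\Pi\to\Pi.$$
It is a linear combination of excursion operators. (If $E\ne K$, view $V$ as a $\widehat G$-summand of its induction to $\widehat G\rtimes W_K$.) By the defining property of $\varphi_\pi$ [FS, IX.4.1], it is the scalar $\operatorname{tr}(a\mid F'^{\otimes j})$.

Hence this trace vanishes on the annihilator of $F_j$, which is a two-sided ideal. Since $F'^{\otimes j}$ is semisimple, that ideal annihilates it. So every irreducible constituent of $F'^{\otimes j}$ under $\mathcal W_j$ is a constituent of $F_j$.

Let $\tau$ be an irreducible representation of $W_E$ with multiplicity $e'>0$ in $F'$ and multiplicity $e$ in $F$. By Schur–Weyl duality, $F'^{\otimes j}$ contains $\tau^{\boxtimes j}\otimes[\mathbf p]$ for each partition $\mathbf p$ of $j$ with at most $e'$ parts. Here $[\mathbf p]$ is the corresponding irreducible representation of $\mathfrak S_j$. These representations of $\mathcal W_j$ are irreducible and pairwise distinct. By Weyl's formula, the corresponding representations of $GL_{e'}$ have dimension at most $(j+e')^{e'^2}$. Counting the copies of $\tau^{\boxtimes j}$ in $F_j$ gives
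$$e^j\ \ge\ \sum_{\mathbf p}\dim[\mathbf p]\ \ge\ \frac{e'^{\,j}}{(j+e')^{e'^2}}.$$
Letting $j\to\infty$, we get $e\ge e'$. Thus $F'$ embeds in $F$. Both have dimension $n$, so $F\simeq F'$. ∎
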